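\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\newtheorem{df}{\textbf{Definition}}
\newtheorem{cor}{\textbf{Corollary}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Coch}{\operatorname{Co}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sm}{\mathrm{sm}}

\title{{\bf Duality for universal unitary completions of locally algebraic representations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

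\begin{document}
\maketitle

\begin{abstract}
We prove a duality theorem for the derived universal unitary completion of a locally algebraic representation of any semisimple $p$-adic group, assuming only that no Jacquet exponent is a $p$-adic unit. It is the analogue, in all ranks and all weights, of the self-duality which Colmez obtained for $\GL_2(\Q_p)$ from $(\varphi,\Gamma)$-modules. It follows that these completions have finite-dimensional cohomology for every compact open subgroup, with Poincar\'e duality. It also follows that the derived completion of such a principal series, if the latter has an invariant norm, can be admissible only for products of copies of $\SL_2(\Q_p)$, up to isogeny. We do not prove the Breuil-Schneider conjecture.
\end{abstract}

\section{Introduction}

For $\GL_2(\Q_p)$ one knows much more than the existence of invariant norms. Take an irreducible two-dimensional crystalline representation, with distinct Hodge-Tate weights and distinct Frobenius eigenvalues. Let $\Pi$ be the universal unitary completion of the associated locally algebraic representation, and let $\delta$ be its central character. Berger and Breuil [BB] proved that $\Pi$ is nonzero and admissible. Colmez [Co] placed it in an exact sequence
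$$
0\rightarrow \Pi^*\otimes\delta\rightarrow D\boxtimes_{\delta}\mathbb{P}^1\rightarrow \Pi\rightarrow 0.
$$
The middle term is built from a module on which the variable of the Iwasawa algebra is invertible. The sequence should therefore be read as a self-duality: $\Pi$ is the first local cohomology of its own dual. See Kohlhaase [Ko] for this point of view modulo $p$. The results of [BB] and [Co] rest on $(\varphi,\Gamma)$-modules.

\medskip

\noindent For other groups, attention has centered on whether the completion is nonzero. Breuil and Schneider [BS] conjectured a criterion, and Hu [Hu] proved its necessity. Sufficiency was proved by Sorensen [So] for discrete series, by Grosse-Kl\"onne [GK] for unramified representations of small weight, and in many cases for $\GL(n)$ by patching [CEG+], [Py]. This paper falls short of that conjecture, and adds no new case of it. It addresses the next question, namely how much of the structure found for $\GL_2(\Q_p)$ survives. We show that the duality does, for every group and every weight, and that admissibility does not.

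\medskip

\noindent Let $G$ be the group of $\Q_p$-points of a connected semisimple $\Q_p$-group, of dimension $d$ and split rank $r$. Restriction of scalars is allowed, so $\SL_n(F)$ is an example. Fix a finite extension $E/\Q_p$, with integers $\OO$. Let
$$
V=\xi\otimes_E\pi,
$$
where $\xi$ is algebraic and $\pi$ is smooth of finite length.

\medskip

\noindent {\it The derived completion}: By Schneider and Stuhler [SS], $\pi$ has a resolution $Q_\bullet$ of length at most $r$ by finite sums of compact inductions $\ind_J^G\sigma$. Here $J$ is compact open, and $\sigma$ is smooth and finite-dimensional. We fix such a resolution. Choosing lattices in the $\xi\otimes\sigma$, and rescaling them, we get a complex $C$ of $\OO[G]$-modules with $C[1/p]=\xi\otimes Q_\bullet$. Let $\hat{C}$ be its $p$-adic completion, and put
$$
\hat{V}^\bullet=\hat{C}[1/p].
$$
This complex of unitary Banach representations is well defined up to homotopy. The Hausdorff quotient of its zeroth homology is the universal unitary completion $\hat{V}$.

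\medskip

\noindent {\it The two duals}: The complex $C^*=\Hom_{\OO}(C,\OO)$ consists of compact modules, and $H^0(C^*)[1/p]$ is the continuous dual of $\hat{V}$. Let $C^\dagger\subset C^*$ be the subcomplex of those $\ell$ whose matrix coefficients $g\mapsto\ell(gv)$ all have compact support. It is again made of compact inductions. Suppose $\pi$ is absolutely irreducible. By Bernstein and [SS], $\Ext^i_G(\pi,C_c^\infty(G))$ is nonzero in a single degree $s$, where it is an irreducible representation $\pi^\sharp$, the Zelevinsky-Aubert dual of $\pi^\vee$. Hence the completion of $C^\dagger$ gives the derived completion of $V^\sharp=\xi^\vee\otimes\pi^\sharp$, shifted into degree $s$. For an irreducible principal series, $s=r$ and $V^\sharp$ is the contragredient of $V$.

\medskip

\noindent {\it The hypothesis}: Let $P=MN$ be a maximal proper parabolic subgroup, and let $z$ be a non-compact element of the split center of $M$. It acts on
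$$
H_*(\mathfrak{n},\xi)\otimes\pi_N,
$$
the tensor product of Lie algebra homology with the unnormalized Jacquet module. We call $V$ {\it non-resonant} if, for every such $P$, no eigenvalue of $z$ is a $p$-adic unit. Supercuspidal $\pi$ always qualify. In a family induced from the unramified twists of a supercuspidal, the condition fails only when the slopes lie on one of finitely many affine hyperplanes. In the example of $\GL_2(\Q_p)$ it just excludes the ordinary case.

\medskip

\noindent Our main theorem compares the two duals.

\medskip

\noindent {\bf Theorem A}. {\it Let $V$ be non-resonant. There is a constant $c$ with the following property. For every torsion-free open pro-$p$ subgroup $U\subset G$, every continuous representation $\tau$ of $U$ on a finite free $\OO$-module, and all $i$ and $n$, the kernel and cokernel of
$$
H^i(U,\tau\otimes C^\dagger/p^n)\rightarrow H^i(U,\tau\otimes C^*/p^n)
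$$
are killed by $p^c$. In particular, so are the kernel and cokernel of}
$$
H^i(C^\dagger/p^n)\rightarrow \varinjlim_U H^i(U,C^*/p^n).
$$

\noindent The last group is the local cohomology of $C^*/p^n$ over the Iwasawa algebra. Thus the completion of $V^\sharp$ is the local cohomology of the dual of the completion of $V$. The quotient $C^*/\hat{C}^\dagger$ plays the role of $D\boxtimes_\delta\mathbb{P}^1$. The essential point is that $c$ depends on neither $U$ nor $n$. Some hypothesis is needed. For the trivial representation of $\SL_2(\Q_p)$, the map in degree zero is $0\rightarrow\OO/p^n$.

\medskip

\noindent The first consequence is that $\hat{V}^\bullet$ has the cohomological finiteness of an admissible representation.

\medskip

\noindent {\bf Theorem B}. {\it Let $V$ be non-resonant, let $U\subset G$ be compact open, and let $W$ be a finite-dimensional continuous representation of $U$ over $E$. Then $H^i(U,W\otimes\hat{V}^\bullet)$ is finite-dimensional for all $i$. If $\pi$ is absolutely irreducible, there is a perfect pairing}
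$$
H^i(U,W\otimes\hat{V}^\bullet)\times H^{d-s-i}(U,W^\vee\otimes\hat{V}^{\sharp\bullet})\rightarrow E.
$$

\noindent The second is that it is almost never admissible. Let $U_0$ be a uniform open subgroup, let $U_m=U_0^{p^m}$, and let $\Lambda=\OO[[U_0]]$. We call $\hat{V}^\bullet$ admissible if each $H^i(C^*)[1/p]$ is finitely generated over $\Lambda[1/p]$.

\medskip

\noindent {\bf Theorem C}. {\it Let $V$ be non-resonant, and suppose that it has an invariant norm. If $\hat{V}^\bullet$ is admissible, then $\dim\pi^{U_m}=O(p^{rm})$. If moreover $G$ is quasi-split and $\pi$ is a principal series, then $\operatorname{Lie}G\simeq\mathfrak{sl}_2(\Q_p)^r$.}

\medskip

\noindent In general these are statements about complexes, since we do not prove that the higher homology of $\hat{V}^\bullet$ vanishes. In the range treated in [GK] it does, and we obtain statements about $\hat{V}$ itself (Corollary 2). One consequence concerns $\hat{V}$ in every case. It is a $p$-adic Howe-Moore theorem (Corollary 1).

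\medskip

\noindent The proof is local. Both duals are spaces of matrix coefficients: $C^\dagger$ consists of maps from $C$ to compactly supported functions on $G$, and $C^*$ of maps to all continuous functions. Between the two lie the functions which are uniformly smooth on both sides. Using Lazard's theory, we show that these have the same cohomology as all continuous functions. Modulo compact support, they are built from parabolically induced representations, and non-resonance makes $C$ orthogonal to those. The open mapping theorem supplies the uniform constant.

\medskip

\noindent Several of these ideas are borrowed. That a uniformly smooth function becomes invariant under a unipotent radical near infinity is the basis of the Casselman-Bernstein theory of asymptotics, see [BK]. Lemma 1 is close to the computations of derived smooth induction by Schneider and Sorensen [ScSo]. Higher smooth duals are due to Kohlhaase [Ko]. Bernstein-Zelevinsky duality for locally analytic principal series, before completion, was studied by Strauch and Wu [SW].

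\section{Functions on a semisimple group}

\subsection{Notation}

All group cohomology is computed with continuous cochains, and $\Coch^\bullet(H,X)$ denotes the cochain complex. For complexes we take hypercohomology. We use long exact sequences for extensions with a continuous set-theoretic section, and Shapiro's lemma for closed subgroups of locally profinite groups. We use the Hochschild-Serre spectral sequence in two situations: when the normal subgroup is open, and when the group is compact, the module is Banach, and the cohomology of the normal subgroup is Hausdorff. See [CW]. For a $p$-adic Lie group $H$ we put
$$
H^b_{\st}(H,X)=\varinjlim_{H'}H^b(H',X),
$$
the limit being over compact open subgroups. This is a smooth $H$-module.

\medskip

\noindent We need the following results of Lazard [La]. A torsion-free $p$-adic analytic pro-$p$ group is a Poincar\'e group, and $\Z_p$ has a finite free resolution over its Iwasawa algebra. The mod $p$ cohomology ring of a uniform group is generated in degree one. The cohomology of a finite-dimensional $E$-representation of a compact $p$-adic Lie group is the invariant part of its Lie algebra cohomology.

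\medskip

\noindent In this section $A=\OO/p^n$. Consider the spaces of functions $G\rightarrow A$,
$$
\CC_c\subset\CC_u\subset\CC.
$$
Here $\CC$ consists of all locally constant functions, with the compact-open topology. The subspace $\CC_u$ consists of those which are invariant on both sides under some open subgroup, and $\CC_c$ of those with compact support. These two subspaces are given the discrete topology. The group $G\times G$ acts by $((l,g)f)(x)=f(l^{-1}xg)$.

\subsection{Uniformly smooth functions}

\begin{lem}
Let $H\subset G\times G$ be compact open, and let $\tau$ be a continuous representation of $H$ on a finite free $\OO$-module. Then
$$
H^i(H,\tau\otimes\CC_u)\overset{\sim}{\longrightarrow}H^i(H,\tau\otimes\CC)\quad\text{for all }i.
$$
\end{lem}

\noindent {\it Proof}. Embed $G$ in some $\GL_N(\Q_p)$, and let $\mathfrak{L}=\mathfrak{g}\cap p^2M_N(\Z_p)$. Put $U_m=\exp(p^m\mathfrak{L})$. For $g\in G$, the stabilizer of $g$ in $U_m\times U_m$ is isomorphic, by the second projection, to
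$$
S_m(g)=U_m\cap g^{-1}U_mg=\exp(p^m\mathfrak{L}_g),\qquad \mathfrak{L}_g=\mathfrak{L}\cap\Ad(g^{-1})\mathfrak{L}.
$$
Since $[\mathfrak{L}_g,\mathfrak{L}_g]\subset p^2\mathfrak{L}_g$, this group is uniform, and $S_{m+1}(g)=S_m(g)^p$. Restriction from $S_m(g)$ to $S_{m+1}(g)$ kills $H^1(\cdot,\F_p)$, and hence all mod $p$ cohomology of positive degree. Filtering $A$ by powers of $p$, we see that
$$
H^b(S_m(g),A)\rightarrow H^b(S_{m+n}(g),A)
$$
is zero for $b>0$, whatever $g$ is.

As a $U_m\times U_m$-module, $\CC$ is the product over double cosets of the modules coinduced from the $S_m(g)$. By Shapiro's lemma, a class in $H^b(U_m\times U_m,\CC)$ vanishes exactly when its evaluations in all the $H^b(S_m(g),A)$ do. So every class of positive degree dies at level $m+n$. Therefore $H^b_{\st}(G\times G,\CC)$ is $\CC_u$ for $b=0$, and is zero otherwise. The same holds for the discrete module $\CC_u$.

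Now take the Hochschild-Serre spectral sequences for the open normal subgroups of $H$ which act trivially on $\tau/p^n$, and pass to the limit. For $X=\CC_u$ and for $X=\CC$ we get
$$
H^a(H,\tau\otimes H^b_{\st}(G\times G,X))\Rightarrow H^{a+b}(H,\tau\otimes X).
$$
The inclusion is an isomorphism on the left-hand sides. $\square$

\subsection{Behaviour at infinity}

Fix a maximal split torus $S$ and a minimal parabolic subgroup containing it, with simple roots $\alpha_1,\ldots,\alpha_r$. Let $S^+$ be the set of $t\in S$ with all $|\alpha_j(t)|\leq1$. Let $K$ be a special maximal compact subgroup adapted to $S$, and let $\mu$ be the Cartan projection of $G$ to the positive chamber. We normalize it by $\alpha_j(\mu(t))=v_p(\alpha_j(t))$ for $t\in S^+$. It is proper and $K$-biinvariant, and
$$
\|\mu(lgh)-\mu(g)\|\leq\|\mu(l)\|+\|\mu(h)\|.
$$
The centralizer of $S$ is compact modulo $S$. So, by the Cartan decomposition, there is a compact set $\Omega$ such that each $g$ can be written
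$$
g=h_g\,t_g\,k_g,\qquad h_g\in\Omega,\quad t_g\in S^+,\quad k_g\in K.
$$
We fix one such expression for each $g$.

\medskip

\noindent Let $\alpha$ be a simple root. Let $P=MN$ be the standard maximal parabolic with $\alpha$ occurring in $N$. Put $\beta(g)=Pk_g\in P\backslash G$. This map is asymptotically equivariant, in the following sense.

\begin{lem}
Let $\phi$ be a locally constant function on $P\backslash G$, and let $\Theta\subset G$ be compact. If $\alpha(\mu(g))$ is large enough, then
$$
\phi(\beta(lgh))=\phi(\beta(g)h)\quad\text{for all }l,h\in\Theta.
$$
\end{lem}

\noindent {\it Proof}. Let $Y\subset\wedge^{\dim N}\mathfrak{g}$ be the subrepresentation generated by the line $y_0=\wedge^{\dim N}\mathfrak{n}$. Let $G$ act on it on the right, through $\Ad(g^{-1})$. The stabilizer of $y_0$ is $P$, so $P\backslash G$ embeds in $\mathbb{P}(Y)$. Since $Y=U(\bar{\mathfrak{n}})y_0$, every other weight of $S$ in $Y$ is obtained from that of $y_0$ by subtracting a nonempty sum of roots in $N$. So, as $\alpha(t)\rightarrow0$ with $t\in S^+$, the image of $t$ in $\mathbb{P}(\operatorname{End}Y)$ tends to the $S$-equivariant projection onto $y_0$.

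Consider a sequence with $\alpha(\mu(g_i))\rightarrow\infty$. After passing to a subsequence, $g_i$ converges in $\mathbb{P}(\operatorname{End}Y)$ to an operator of rank one, whose image is the line $\lim\beta(g_i)$. Suppose the lemma fails for $g_i,l_i,h_i$. We may assume $l_i\rightarrow l$ and $h_i\rightarrow h$. The same description applies to $l_ig_ih_i$. Comparing the images of the two limits gives $\lim\beta(l_ig_ih_i)=(\lim\beta(g_i))h$. As $\phi$ is locally constant, this is a contradiction. $\square$

\begin{thm}
The quotient $\CC_u/\CC_c$ has a $G\times G$-stable filtration with $r$ graded pieces, each of the form $\Ind_P^GW$. Here $P=MN$ is a maximal proper parabolic, $W$ is a smooth $A[G\times M]$-module, and the induction is in the second variable.
\end{thm}

\noindent {\it Proof}. Let $\mathcal{I}_\alpha\subset\CC_u$ consist of the functions on whose support $\alpha\circ\mu$ is bounded. It is a $G\times G$-stable ideal for the pointwise product. Put
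$$
\mathcal{F}_j=\mathcal{I}_{\alpha_1}\cap\cdots\cap\mathcal{I}_{\alpha_j}.
$$
Then $\mathcal{F}_0=\CC_u$, and $\mathcal{F}_r=\CC_c$ because $G$ is semisimple. Fix $j$, write $\alpha=\alpha_j$, and let $P$ and $\beta$ be as above. The quotient $\mathcal{J}=\mathcal{F}_{j-1}/\mathcal{F}_j$ is an ideal of $\CC_u/\mathcal{I}_\alpha$.

For $\phi\in C^\infty(P\backslash G,A)$, let $\tilde{\phi}$ be equal to $\phi\circ\beta$ where $\alpha\circ\mu\geq m$, and to zero elsewhere. By Lemma 2 with $\Theta=K$, it lies in $\CC_u$ for large $m$. Its class modulo $\mathcal{I}_\alpha$ does not depend on $m$. We get a unital ring homomorphism
$$
C^\infty(P\backslash G,A)\rightarrow\CC_u/\mathcal{I}_\alpha.
$$
By Lemma 2 again, it commutes with right translations, and its image is fixed by left translations. So $\mathcal{J}$ is the module of sections of a $G$-equivariant sheaf on the profinite set $P\backslash G$. Let $W$ be the stalk at the base point. It is a quotient of $\mathcal{J}$, and hence a smooth $G\times P$-module. The natural map $\mathcal{J}\rightarrow\Ind_P^GW$ is an isomorphism on all stalks, so it is an isomorphism.

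It remains to see that $N$ acts trivially on $W$. Let $f\in\mathcal{F}_{j-1}$ be biinvariant under an open subgroup $U\subset K$. Let $x\in N$, and put $U'=U\cap xUx^{-1}$. Suppose $\beta(g)\in PU'$. Then $k_g=bu$, with $b\in P\cap K$ and $u\in U'$. Writing $h=h_g$ and $t=t_g$, we have
$$
f(g)=f(htb),\qquad f(gx)=f(htbx)=f\big(h\,(tbxb^{-1}t^{-1})\,h^{-1}\cdot htb\big).
$$
The element $bxb^{-1}$ stays in a compact subset of $N$, and $t$ contracts that subset to $1$ as $\alpha(\mu(g))\rightarrow\infty$. Since $h\in\Omega$, the two values agree once $\alpha(\mu(g))$ is large. Hence the characteristic function of $PU'$ kills $xf-f$ in $\mathcal{J}$, and $xf-f$ has zero image in $W$. $\square$

\section{Orthogonality to parabolic induction}

\subsection{Banach coefficients}

From now on, $V=\xi\otimes\pi$ is non-resonant, and $C$ is as in the introduction. Its terms are finite sums of modules $\ind_J^G\tau'$, with $\tau'$ finite free over $\OO$. For a closed subgroup $H\subset G$ and a topological $\OO[H]$-module $X$, we give $\Hom_{\OO}(C,X)$ the topology of pointwise convergence.

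\begin{df}
$\Ext^i_H(C,X)=H^i(H,\Hom_{\OO}(C,X))$.
\end{df}

\noindent The module $\Hom_{\OO}(\ind_J^G\tau',X)$ is coinduced from $J$, so for $H=G$ its cohomology is $H^*(J,\tau'^\vee\otimes X)$. A similar description holds for a parabolic $H=P$. Indeed $P\backslash G/J$ is finite, so each term of $C$ is a finite sum of compact inductions from compact open subgroups of $P$.

\begin{lem}
Let $P=MN$ be a maximal proper parabolic, and let $W$ be a unitary Banach representation of $M$. Then $\Ext^i_P(C,W)=0$ for all $i$.
\end{lem}

\noindent {\it Proof}. Put $X=\xi^\vee\otimes W$, so that $\Hom_{\OO}(C,W)=\Hom_E(Q_\bullet,X)$. For a smooth $E[P]$-module $Q$ there is a natural map
$$
H^b(P,\Hom_E(Q,X))\rightarrow\Hom_P(Q,H^b_{\st}(P,X)).
$$
It is defined by restricting a class to a compact open subgroup fixing $v\in Q$, and evaluating at $v$. It is an isomorphism when $Q=\ind_{J}^P\sigma$, with $J\subset P$ compact open and $\sigma$ finite-dimensional. This follows from Shapiro's lemma, since finite groups have no higher cohomology over $E$. Now $Q_\bullet$ is a projective resolution of $\pi$ among smooth $P$-modules. So we get a spectral sequence
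\begin{equation}\label{first}
\Ext^a_{P,\sm}(\pi,H^b_{\st}(P,X))\Rightarrow\Ext^{a+b}_P(C,W).
\end{equation}

Let $z$ be as in the definition of non-resonance, and let $f$ be its minimal polynomial on $\pi_N$. Call a smooth $E[P]$-module $Y$ {\it negligible} if $N$ acts trivially and $f(z)$ acts bijectively. Kernels and cokernels of maps between negligible modules are negligible. For such a $Y$,
$$
\Ext^a_{P,\sm}(\pi,Y)=\Ext^a_{M,\sm}(\pi_N,Y)=0,
$$
because the central element $f(z)$ acts on this group both by zero and bijectively. By (\ref{first}), it is enough to show that $H^b_{\st}(P,X)$ has a finite filtration with negligible quotients.

Let $U\subset P$ be compact open. The group $N$ acts trivially on $W$ and on $H^j(\mathfrak{n},\xi^\vee)$, so Lazard's comparison theorem gives
$$
H^j(U\cap N,X)=H_j(\mathfrak{n},\xi)^\vee\otimes W.
$$
This is Hausdorff. Take the Hochschild-Serre spectral sequence for $U\cap N\subset U$, and pass to the limit over $U$. We get a spectral sequence of $P$-modules,
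$$
H^a_{\st}(M,H_j(\mathfrak{n},\xi)^\vee\otimes W)\Rightarrow H^{a+j}_{\st}(P,X).
$$
On the left $N$ acts trivially, and $z$ acts through the coefficients. The action of $z$ on $H_j(\mathfrak{n},\xi)$ is diagonalizable. If $\eta$ is one of its eigenvalues and $\gamma$ is a root of $f$, then $|\eta\gamma|\neq1$ by non-resonance. As $z$ is an isometry of $W$, the operator $\eta^{-1}z-\gamma$ is invertible on $W\otimes_EE(\gamma)$. Hence $f(z)$ is bijective on $H_j(\mathfrak{n},\xi)^\vee\otimes W$. So the terms on the left are negligible, and so are those on every later page. $\square$

\subsection{A uniform bound for torsion coefficients}

\begin{thm}
For each $i$ there is a constant $c_i$ such that
$$
p^{c_i}\Ext^i_G(C,\Ind_P^GW)=0
$$
for every standard maximal proper parabolic $P=MN$, and every smooth $\OO[M]$-module $W$ which is killed by some power of $p$.
\end{thm}

\noindent {\it Proof}. There are finitely many $P$, so we fix one. The complex $\Hom_{\OO}(C,\Ind_P^GW)$ is coinduced from $\Hom_{\OO}(C,W)$. Hence the group in question is $\Ext^i_P(C,W)$.

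First let $B$ be the unit ball of a unitary Banach representation of $M$. Then
$$
\Ext^i_P(C,B)[1/p]=\Ext^i_P(C,B[1/p]),
$$
as one checks term by term on compact open subgroups. By Lemma 3 this vanishes for all $i$. The total cochain complex $\Coch^\bullet(P,\Hom_{\OO}(C,B))$ has torsion-free and $p$-adically complete terms. After inverting $p$ it is therefore an exact complex of Banach spaces. By the open mapping theorem, each $\Ext^i_P(C,B)$ has finite exponent.

For fixed $i$, this exponent is bounded independently of $B$. Otherwise we could choose $B_1,B_2,\ldots$ with exponents tending to infinity. The $p$-adic completion $B$ of their direct sum is again the unit ball of a unitary Banach representation, and each $B_k$ is a direct summand of it. So $\Ext^i_P(C,B)$ would have infinite exponent.

Finally, let $W$ be as in the theorem. It is a quotient of the $p$-adic completion $B$ of a direct sum of modules $\OO[M/M']$, with $M'$ compact open. The kernel $B'$ is an open $M$-stable lattice, so it is a unit ball as well. We conclude by the exact sequence
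$$
\Ext^i_P(C,B)\rightarrow\Ext^i_P(C,W)\rightarrow\Ext^{i+1}_P(C,B').\quad\square
$$

\section{Duality for universal completions}

\subsection{The torsion case}

\noindent {\it Proof of Theorem A}. Fix $U$, $\tau$ and $n$. We let $U$ act on functions by left translation, and $G$ by right translation. For a $U\times G$-module $X$, let $\KK(X)$ be the total complex of
$$
\Coch^\bullet\big(G,\Hom_{\OO}(C,\Coch^\bullet(U,\tau\otimes X))\big).
$$
The contribution of a term $\ind_J^G\tau'$ of $C$ has cohomology $H^*(U\times J,\tau\otimes\tau'^\vee\otimes X)$. Since $C$ is bounded, Lemma 1 shows that
\begin{equation}\label{second}
\KK(\CC_u)\rightarrow\KK(\CC)
\end{equation}
is a quasi-isomorphism.

Next we identify $\KK(\CC_c)$ and $\KK(\CC)$. As a $J$-module, $\CC_c$ is a direct sum of copies of $C^\infty(J,A)$, and $\CC$ is a product of such copies. So in both cases there is no higher cohomology in the direction of $G$, and we may replace $\Coch^\bullet(G,\cdot)$ by $G$-invariants. Sending $\ell$ to its matrix coefficients $v\mapsto(g\mapsto\ell(gv))$ gives isomorphisms
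$$
C^*/p^n\simeq\Hom_G(C,\CC),\qquad C^\dagger/p^n\simeq\Hom_G(C,\CC_c).
$$
Under these, left translation becomes the contragredient action. Hence $H^i\KK(\CC_c)\rightarrow H^i\KK(\CC)$ is the map in Theorem A. By (\ref{second}), its kernel is a quotient of $H^{i-1}\KK(\CC_u/\CC_c)$, and its cokernel embeds in $H^i\KK(\CC_u/\CC_c)$.

Let $\Ind_P^GW$ be one of the $r$ graded pieces in Theorem 1. We have
$$
\Coch^\bullet(U,\tau\otimes\Ind_P^GW)=\Ind_P^G\Coch^\bullet(U,\tau\otimes W),
$$
and $\Ind_P^G$ is exact on smooth modules. So there is a spectral sequence
$$
\Ext^a_G\big(C,\Ind_P^GH^b(U,\tau\otimes W)\big)\Rightarrow H^{a+b}\KK(\Ind_P^GW).
$$
Here $H^b(U,\tau\otimes W)$ is a smooth $A[M]$-module, which vanishes unless $0\leq b\leq d$. By Theorem 2, the group $H^i\KK(\CC_u/\CC_c)$ is killed by
$$
p^{\,r(c_i+c_{i-1}+\cdots+c_{i-d})}.
$$
This does not depend on $U$, $\tau$ or $n$. Both groups in Theorem A vanish unless $0\leq i\leq d+r$, so one constant serves for all $i$. The last assertion follows by taking $\tau=\OO$ and passing to the limit over $U$, since $C^\dagger/p^n$ is a complex of smooth modules. $\square$

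\medskip

\noindent In degree zero no derived functors are involved, and we obtain a statement of Howe-Moore type.

\begin{cor}
Let $\ell$ be a continuous linear form on $\hat{V}$ such that $\|g\ell-\ell\|\rightarrow0$ as $g\rightarrow1$. Then $g\mapsto\ell(gv)$ vanishes at infinity, for every $v\in V$.
\end{cor}

\noindent {\it Proof}. We may assume $\ell\in H^0(C^*)$, and that $v$ comes from $C_0$. For each $n$, the reduction of $\ell$ modulo $p^n$ is fixed by some $U$. By Theorem A, $p^c\ell$ is congruent modulo $p^n$ to an element of $C^\dagger$. So $|\ell(gv)|\leq|p|^{n-c}$ outside a compact set. $\square$

\subsection{The Banach case}

\noindent {\it Proof of Theorem B}. By taking invariants under a finite group, we reduce to the case where $U$ is torsion-free and pro-$p$. Let $\tau$ be a stable lattice in $W^\vee$. The cochain complexes of $\tau\otimes\hat{C}^\dagger$ and of $\tau\otimes C^*$ are the inverse limits of their reductions modulo $p^n$, with surjective transition maps. By Theorem A and the $\varprojlim^1$ sequence, the cone of the map between them has cohomology killed by $p^{4c}$. Thus
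\begin{equation}\label{third}
H^i(U,\tau\otimes\hat{C}^\dagger)[1/p]\overset{\sim}{\longrightarrow}H^i(U,\tau\otimes C^*)[1/p].
\end{equation}

Compute cohomology with a finite free resolution of $\Z_p$ over $\Z_p[[U]]$. This shows that $H^i(U,\tau\otimes C^\dagger/p^n)$ is countable. It also shows that $H^i(U,\tau\otimes C^*/p^n)$ and $Y^i=H^i(U,\tau\otimes C^*)$ are compact. By Theorem A, the compact group $p^cH^i(U,\tau\otimes C^*/p^n)$ is countable, and therefore finite. It contains $p^cY^i/p^nY^i$ when $n>c$. Taking $n=c+1$, the topological Nakayama lemma shows that $p^cY^i$ is finitely generated over $\Z_p$. So both sides of (\ref{third}) are finite-dimensional.

As $G$ is semisimple, the Poincar\'e group $U$ is orientable. Hence $Y^{d-i}$ is the Pontryagin dual of
$$
D^i=H^i(U,\tau^\vee\otimes C\otimes\Q_p/\Z_p).
$$
It follows that $D^i$ is the sum of a divisible group of finite corank and a group of finite exponent. In the exact sequence
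$$
0\rightarrow\Ext^1_{\Z_p}(\Q_p/\Z_p,D^{i-1})\rightarrow H^i(U,\tau^\vee\otimes\hat{C})\rightarrow\Hom(\Q_p/\Z_p,D^i)\rightarrow0,
$$
the first term therefore has finite exponent. After inverting $p$, we find that $H^i(U,W\otimes\hat{V}^\bullet)$ is the dual of the finite-dimensional space $Y^{d-i}[1/p]$.

If $\pi$ is absolutely irreducible, $\hat{C}^\dagger[1/p]$ is homotopy equivalent to $\hat{V}^{\sharp\bullet}[-s]$. Then (\ref{third}) identifies $Y^{d-i}[1/p]$ with $H^{d-s-i}(U,W^\vee\otimes\hat{V}^{\sharp\bullet})$. $\square$

\subsection{Failure of admissibility}

We recall the dimension theory of $\Lambda=\OO[[U_0]]$, see [Ve] and [AB]. The rings $\Lambda$ and $\Lambda[1/p]$ are Auslander regular. The grade $j(X)$ of a finitely generated $\Lambda[1/p]$-module is the least $a$ with $\Ext^a(X,\Lambda[1/p])\neq0$. The grade of an extension is the minimum of the two grades. The module $\Ext^a(X,\Lambda[1/p])$ has grade at least $a$, with equality when $a=j(X)$. If $X$ is a finitely generated $\Lambda$-module without $p$-torsion, the Hilbert-Samuel polynomial of $X/p$ has degree $d-j(X[1/p])$. In particular, the coinvariants satisfy
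\begin{equation}\label{fourth}
\dim_{\F_p}(X/p)_{U_m}=O\big(p^{m(d-j(X[1/p]))}\big).
\end{equation}

\noindent {\it Proof of Theorem C}. For a bounded complex $X$ of compact $\Lambda$-modules, let $\mathcal{E}^a(X)$ be the Pontryagin dual of
$$
\varinjlim_{m,n}H^{d-a}(U_m,X\otimes^{L}p^{-n}\Z/\Z).
$$
This is a $\Z_p$-linear contravariant cohomological functor. By Poincar\'e duality, $\mathcal{E}^a(\Lambda)$ is $\Lambda$ for $a=0$, and is zero otherwise. Using a finite free resolution, we get the local duality $\mathcal{E}^a(X)=\Ext^a_\Lambda(X,\Lambda)$ for every finitely generated module $X$.

The complex $C^\dagger$ lives in degrees $0,\ldots,r$. So the second assertion of Theorem A gives
\begin{equation}\label{fifth}
\mathcal{E}^a(C^*)[1/p]=0\quad\text{for }a<d-r.
\end{equation}
Here the uniformity of the constant is used.

Put $X^b=H^b(C^*)$. By assumption, $X^b$ has a finitely generated submodule with torsion quotient. That quotient is compact, so it has finite exponent by Baire's theorem. Hence we have a spectral sequence of finitely generated $\Lambda[1/p]$-modules,
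$$
\Ext^a(X^b[1/p],\Lambda[1/p])\Rightarrow\mathcal{E}^{a-b}(C^*)[1/p].
$$
Let $g$ be the least of the grades of the $X^b[1/p]$, attained at $b=b_0\geq0$. The terms with $a<g$ vanish, and those with $a>g$ have grade greater than $g$. The term with $(a,b)=(g,b_0)$ has grade exactly $g$, so it cannot be cancelled. By (\ref{fifth}), $g-b_0\geq d-r$. In particular $j(X^0[1/p])\geq d-r$.

The module $X^0$ has no $p$-torsion, so it is finitely generated. Since $V$ has an invariant norm, it embeds in $\hat{V}$. Therefore $X^0[1/p]$ surjects onto the dual of the finite-dimensional subspace $\xi\otimes\pi^{U_m}$. If $\xi^\circ$ is a $U_0$-stable lattice in $\xi$, it follows that $(\xi^\circ\otimes X^0)_{U_m}$ has rank at least $\dim\pi^{U_m}$. For large $m$ the group $U_m$ acts trivially on $\xi^\circ/p$, and (\ref{fourth}) gives
$$
\dim\pi^{U_m}\leq\dim\xi\cdot\dim_{\F_p}(X^0/p)_{U_m}=O(p^{rm}).
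$$

Finally, let $G$ be quasi-split, with Borel subgroup $TN$, and let $\pi$ be a principal series. For large $m$, the dimension of $\pi^{U_m}$ is the number of $U_m$-orbits on the flag variety, which grows like $p^{m\dim N}$. So $\dim N\leq r$. Then every positive root is simple, with a one-dimensional root space, which means that $\mathfrak{g}\simeq\mathfrak{sl}_2(\Q_p)^r$. $\square$

\subsection{Small weights}

We finish with a family of examples, in every rank, where the complexes can be dispensed with. Let $G$ be split adjoint over $\Q_p$, and let $K=G(\Z_p)$. Let $\xi$ be irreducible of highest weight $\lambda$, with
$$
\langle\lambda+\rho,\gamma^\vee\rangle\leq p\quad\text{for all positive roots }\gamma.
$$
Let $\xi^\circ$ be a lattice stable under the group scheme. The Hecke algebra of $\ind_K^G\xi^\circ$ is a polynomial ring in operators $T_1,\ldots,T_r$, supported on the double cosets of the fundamental coweights.

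\begin{thm}[Grosse-Kl\"onne]
For all $a_1,\ldots,a_r\in\OO$, the Koszul complex $C$ of the operators $T_j-a_j$ on $\ind_K^G\xi^\circ$ is a resolution of a free $\OO$-module $L$.
\end{thm}

\noindent {\it Proof}. See Theorem 1.1 of [GK], case (iii). $\square$

\medskip

\noindent The transposes of the $T_j$ are, up to units and order, the corresponding operators for the dual lattice. Its highest weight satisfies the same inequalities. So $C^\dagger$ is a shifted Koszul complex to which Theorem 3 applies. Its only cohomology is a free module $L^\sharp$, in degree $r$. We write $L[1/p]=\xi\otimes\pi$. For Zariski generic $a_j$, the representation $\pi$ is an irreducible unramified principal series, and $L^\sharp$ is a lattice in $\xi^\vee\otimes\pi^\vee$.

\begin{cor}
Suppose that $\pi$ is an irreducible principal series, and that $V=\xi\otimes\pi$ is non-resonant. Put $L^*=\Hom_{\OO}(L,\OO)$.
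\begin{enumerate}
\item[(1)] There is a constant $c$ such that, for all $n$, the group $H^i_{\st}(G,L^*/p^n)$ is killed by $p^c$ when $i\neq r$, and so are the kernel and cokernel of a natural $G$-map
$$
L^\sharp/p^n\rightarrow H^r_{\st}(G,L^*/p^n).
$$
\item[(2)] If $G$ has a simple factor of rank at least two, the nonzero Banach representation $\hat{V}$ is not admissible.
\end{enumerate}
\end{cor}

\noindent {\it Proof}. As $L$ is free, the resolution $C\rightarrow L$ splits over $\OO$. So $L^*\rightarrow C^*$ is a homotopy equivalence of complexes of topological $\OO$-modules, and (1) is Theorem A. Freeness also shows that $L$ defines an invariant norm. Since $C^*$ has no higher cohomology, $\hat{V}$ is admissible exactly when $\hat{V}^\bullet$ is. So (2) follows from Theorem C. $\square$

\end{document}
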